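\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dbar}{\bar\partial}

\begin{document}

\title{Todd Genera, Green Functions and Holomorphic Group Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a projective manifold has nonzero Todd genus whenever it has a generically large Galois cover with acylindrically hyperbolic group. No assumption is made on curvature, asphericity, cohomology or linear representations. For these groups we deduce the holomorphic localization formula of Block and Weinberger, and the invariance of higher Todd classes under homology equivalences of covers, with no appeal to the Novikov conjecture.
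\end{abstract}

\maketitle

\section{Introduction}

This paper asks when the fundamental group alone prevents the Todd genus of a projective manifold from vanishing. We come to the question through the holomorphic version of the Novikov conjecture.

Hirzebruch's formula
\begin{equation}
\chi(M,\cO_M)=\langle \Td(M),[M]\rangle
\end{equation}
shows that the Todd genus is a birational invariant. Rosenberg \cite{Ro} conjectured the same for the image of the whole Todd class in $H_*(B\pi;\mathbb Q)$. Block and Weinberger \cite{BW} proved this for every group, and even in $K_0(B\pi)$. They explained that no Novikov conjecture is needed because birational equivalence is {\em hereditary}: it can be checked locally on the target.

They then turned to hypotheses that do not look hereditary. If a cyclic group acts trivially on the holomorphic $L^2$ cohomology of the universal cover, they localize the higher Todd genera at the fixed set, assuming the analytic Novikov conjecture. They also ask whether a holomorphic map that is a homology equivalence on $\pi$-covers preserves the higher Hirzebruch genera. Their assumption is a real one: a recent preprint \cite{OAI} gives a counterexample to its reduced form.

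The simplest case already shows what is at stake. If an \'etale map of degree greater than one is such an equivalence, the Todd genus must vanish. This does happen for abelian varieties. One would like to know that it cannot happen when the fundamental group is large and far from abelian.

Let $X$ be a connected smooth complex projective variety of dimension $n\geq1$, and let $Y\to X$ be a connected Galois cover with group $\Gamma$. Call a point of $Y$ {\em free} if it lies on no compact irreducible analytic subset of positive dimension. Following Koll\'ar \cite{Ko2}, the cover is {\em generically large} if the points over a very general point of $X$ are free. Koll\'ar conjectured that a generically large universal cover forces $\chi(X,K_X)\geq0$, and raised the question of strict positivity for varieties of general type \cite[Chapters 17, 18]{Ko3}. For abelian $\Gamma$ the inequality is due to Green and Lazarsfeld \cite{GL}, while Ein and Lazarsfeld \cite{EL} showed that strictness can fail.

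Gromov \cite{Gr} proved strict positivity when a K\"ahler form has a bounded primitive on $Y$. This was extended by Eyssidieux \cite{Ey} and by Bei, Diverio, Eyssidieux and Trapani \cite{BDET}. Deng and Wang \cite{DW} proved Koll\'ar's inequality for linear groups. These arguments start from a linear representation of $\Gamma$, or from a positive cohomology class that becomes exact on $Y$. An abstract group supplies neither, and our main theorem uses neither.

\begin{thm}\label{main}
Suppose that $Y\to X$ is generically large and $\Gamma$ is acylindrically hyperbolic. Then the $L^2$ holomorphic $n$-forms on $Y$ realize all finite jets at any finite set of free points, and
\[
\chi(X,K_X)=(-1)^n\langle \Td(X),[X]\rangle>0 .
\]
\end{thm}

Acylindrically hyperbolic groups \cite{Os} include the nonelementary hyperbolic and relatively hyperbolic groups, most mapping class groups, and $\mathrm{Out}(F_r)$ for $r\geq 2$. As far as we know, the theorem is new already for word hyperbolic groups. Its analytic core is the construction of Green functions. We abbreviate plurisubharmonic to psh, and fix a compact set $B\subset Y$ such that the translates of its interior cover $Y$.

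\begin{thm}\label{green}
Under the same hypotheses, for every $x\in Y$ there is a psh function $\psi\leq0$ on $Y$, with Lelong number at least $1$ at $x$, such that
\[
\#\{g\in\Gamma:\ \sup_{gB}\psi<-\theta\}\leq C\theta^{-n}\qquad(0<\theta\leq1).
\]
\end{thm}

Now we can return to the Novikov philosophy. There is no largeness assumption in the next statement.

\begin{thm}\label{novikov}
Let $M$ be a connected smooth projective variety and $\pi$ an acylindrically hyperbolic group. Let $\rho:M\to B\pi$ be surjective on fundamental groups, with associated cover $\widetilde M$.
\begin{enumerate}
\item Let $f:M'\to M$ be a surjective morphism from a connected smooth projective variety. If $f^*$ is bijective on the $L^2$ holomorphic forms of the $\pi$-covers, then
\[
(\rho f)_*(\Td(M')\cap[M'])=\rho_*(\Td(M)\cap[M])\in H_*(B\pi;\mathbb Q).
\]
If $\pi$ is torsion free, the Dolbeault classes agree in $K_0(B\pi)$.
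\item Let a finite group $G$ act holomorphically on $M$, with a lift to an action of $G\times\pi$ on $\widetilde M$. Suppose $G$ acts trivially on the $L^2$ holomorphic forms of $\widetilde M$. Then for each $\tau\in G$, with fixed set $i:M^\tau\to M$ and normal bundle $\nu$,
\[
\rho_*(\Td(M)\cap[M])=(\rho i)_*\Big(\frac{\Td(M^\tau)}{\operatorname{ch}_\tau(\lambda_{-1}\nu^*)}\cap[M^\tau]\Big)\in H_*(B\pi;\mathbb C).
\]
\end{enumerate}
\end{thm}

These hypotheses involve only reduced $L^2$ cohomology. By Hodge theory on the cover, they follow from the unreduced and homological hypotheses of \cite{BW}. Averaging (2) over the generators of a cyclic group gives the formula of that paper. The proof shows that for these groups the global hypotheses are hereditary after all, over the Shafarevich variety.\footnote{The theorem does not follow from known cases of the analytic Novikov conjecture. For any nontrivial $\Lambda$ the group $\Lambda*\mathbb Z$ is acylindrically hyperbolic and retracts onto $\Lambda$, so it inherits any failure of injectivity of assembly for $\Lambda$.}

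We do not treat arbitrary groups or nonprojective K\"ahler manifolds. For the other Hirzebruch genera we settle only the generically large case (Corollary \ref{rigid}).

The next section isolates the one property of $\Gamma$ that we need. Section 3 constructs the Green functions and Section 4 turns them into holomorphic forms. The last section contains the applications.

\section{Groups and shadows}

In a regular tree of valence at least three, a definite fraction of the vertices of any finite set have an adjacent branch that misses the set, and these branches are disjoint. Here is the version that we shall use.

\begin{prop}\label{shadow}
Let $\Gamma$ be acylindrically hyperbolic. There are $\Omega\subset\Gamma$, $a\in\Gamma$, a finite set $F\subset\Gamma$ and $c>0$ with the following properties. First, $\Gamma=\Omega\cup a\Omega$. Second, for every finite $S\subset\Gamma$ there is $S'\subset SF$ with $|S'|\geq c|S|$ such that the sets $s\Omega$, $s\in S'$, are pairwise disjoint.
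\end{prop}

\begin{proof}
We use the projections of Bestvina, Bromberg and Fujiwara \cite[Theorem H]{BBF}, applied to a loxodromic WPD element, which exists by \cite{Os}. They give an infinite virtually cyclic subgroup $E$ of infinite index and, for distinct left cosets $A,Z$ of $E$, nonempty sets $p_A(Z)\subset A$ depending equivariantly on $(A,Z)$. Give each coset the word metric of $E$, and put
\[
d_A(Z,Z')=\operatorname{diam}(p_A(Z)\cup p_A(Z')).
\]
There is $\kappa>0$ such that $d_A(Z,Z)\leq\kappa$ and, for distinct cosets,
\begin{equation}\label{behr}
d_A(Z,Z')>\kappa\ \Longrightarrow\ d_Z(A,Z')\leq\kappa .
\end{equation}
For $y\in A$ put $d_A(y,Z)=\operatorname{diam}(\{y\}\cup p_A(Z))$. These quantities satisfy the triangle inequality. Define
\[
\operatorname{Sh}(y)=\{Z\neq A: d_A(y,Z)\leq\kappa\},\qquad
\Omega=\{\gamma:\gamma E\in \operatorname{Sh}(1)\}.
\]

By equivariance there is a coset $P$ with $1\in p_E(P)$. Choose $a$ stabilizing $P$ with $d_P(E,aE)>2\kappa$. We have $P\in\operatorname{Sh}(1)$. Any other coset $Z$ has $d_P(Z,E)>\kappa$ or $d_P(Z,aE)>\kappa$, so by \eqref{behr} it lies in $\operatorname{Sh}(1)$ or $\operatorname{Sh}(a)$. Thus $\Gamma=\Omega\cup a\Omega$.

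Let $b$ be the size of a ball of radius $20\kappa$ in $E$, and let $F\subset E$ be a ball about $1$ with at least $4b$ elements. Given $S$, let $\mathcal Z$ be the set of cosets meeting it, and fix a coset $O\notin\mathcal Z$. For $A\in\mathcal Z$, delete from $(S\cap A)F$ the at most $b$ points with $d_A(y,O)\leq20\kappa$. In what remains choose a maximal set of points with mutual distances greater than $20\kappa$, and call them {\em marks}. The coset $A$ has at least $\max(3,\,3|S\cap A|/4b)$ marks.

Call a mark $y\in A$ {\em blocked} if $d_A(y,Z)\leq2\kappa$ for some $Z\in\mathcal Z\setminus\{A\}$. Marks in the same coset have disjoint shadows. If the shadows of two marks in different cosets meet, one of them is blocked, by \eqref{behr}. We shall show that at most $|\mathcal Z|$ marks are blocked. The unblocked marks then form a set $S'$ as required, with $|S'|\geq|S|/2b$.

Let $y\in A$ be blocked by $Z$, and put
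\[
\mathcal P=\{P\in\mathcal Z\setminus\{A,Z\}: d_P(A,Z)>3\kappa\}.
\]
For distinct members write $P<P'$ if $d_P(A,P')>\kappa$. This relation is antisymmetric by \eqref{behr}. If $P<P'$ fails, then $d_P(P',Z)>2\kappa$, so $d_{P'}(P,Z)\leq\kappa$ and $d_{P'}(A,P)>2\kappa$. Hence any two members are comparable, and $P<P'$ implies $d_P(A,P')>2\kappa$. If $P_1<P_2<P_3$, then $d_{P_2}(P_1,P_3)>\kappa$, so $d_{P_1}(P_2,P_3)\leq\kappa$ and $P_1<P_3$. So we have a total order.

Let $Z_y$ be its least element, or $Z$ if $\mathcal P$ is empty. Then $d_A(y,Z_y)\leq3\kappa$, and
\begin{equation}\label{first}
d_{A'}(A,Z_y)\leq4\kappa\quad\text{for all }A'\in\mathcal Z\setminus\{A,Z_y\}.
\end{equation}
This is clear if $\mathcal P$ is empty. Otherwise, a coset $A'$ violating it has $d_{Z_y}(A,A')\leq\kappa$. It follows in turn that $A'\neq Z$, that $d_{Z_y}(A',Z)>2\kappa$, and that $d_{A'}(Z_y,Z)\leq\kappa$. Then $A'\in\mathcal P$ and $A'<Z_y$, which is impossible.

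Finally, $y\mapsto Z_y$ is injective. Suppose $Z_y=Z_{y'}$ for distinct marks $y\in A$ and $y'\in A'$. The separation of marks gives $A\neq A'$, and by \eqref{behr} we may assume $d_A(Z_y,A')\leq\kappa$. Then $d_A(y,A')\leq4\kappa$, so $d_A(A',O)>\kappa$ and $d_{A'}(A,O)\leq\kappa$. Therefore
\[
d_{A'}(A,Z_y)\geq d_{A'}(y',O)-3\kappa-\kappa>16\kappa,
\]
contrary to \eqref{first}.
\end{proof}

\section{Counting sections and constructing Green functions}

In this section we prove Theorem \ref{green}. We count the holomorphic sections on $Y$ whose size on $B$ is at least $e^{-\lambda}$ times their norm. For hyperconvex domains in $\mathbb C^n$ the analogous count grows like a capacity times $\lambda^n$, by work of Zakharyuta and Nivoche \cite{Ni}. We argue in the opposite direction, proving the growth first and extracting psh functions from it.

The letters $c,C$ denote positive constants that may change from line to line. They do not depend on the parameters $\lambda,k,t,\theta$. Put $dd^c=i\partial\dbar$. Given a K\"ahler form $\omega$ pulled back from $X$, call $u$ {\em admissible} if it is $\omega$-psh on $Y$ and $u\leq0$, and write $\omega_u=\omega+dd^cu$. We recall three standard tools; see \cite{GZ} for the first two.

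First, the admissible functions whose supremum on a given compact set is at least $-1$ form a compact family in $L^1_{\rm loc}$. Consequently, if $K,K'$ are compact and $K$ has positive measure, there are constants depending on $K,K'$ such that for admissible $u$
\begin{equation}\label{harnack}
u\leq-\lambda\ \text{a.e. on }K,\quad\lambda\geq C\quad\Longrightarrow\quad u\leq-c\lambda\ \text{on }K'.
\end{equation}
Skoda's uniform integrability theorem gives
\begin{equation}\label{skoda}
\sup_Bu\geq-1\quad\Longrightarrow\quad\vol(B\cap\{u\leq-t\})\leq Ce^{-ct}.
\end{equation}

Second, we use the Bedford--Taylor calculus of bounded psh functions. This includes Stokes' formula, the Chern--Levine--Nirenberg bounds, locality on sets $\{u>v\}$, and the inequality $\omega_{\max(u,v)}^n\geq 1_{\{u\geq v\}}\omega_u^n$.

Third, we use the following estimate \cite[Th\'eor\`eme 5.1]{De}.

\begin{thm}[H\"ormander, Demailly]\label{horm}
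On a manifold admitting a complete K\"ahler metric, let $E$ be a Hermitian holomorphic bundle and $\varphi$ a quasi-psh function. Suppose $\Theta(E)+dd^c\varphi\geq\gamma$ in Nakano's sense, where $\gamma$ is a measurable positive definite $(1,1)$-form. Let $\alpha$ be a $\dbar$-closed, locally $L^2$, $(0,1)$-form with values in $K\otimes E$, where $K$ is the canonical bundle. Then $\alpha=\dbar v$ with $\int|v|^2e^{-\varphi}\leq\int|\alpha|_\gamma^2e^{-\varphi}$, provided the right side is finite.
\end{thm}

Fix a positive Hermitian line bundle $A$ on $X$, and let $\cH$ be the space of $L^2$ holomorphic sections of $L=K_X\otimes A$ over $Y$. By Theorem \ref{horm} we may take $A$ so positive that $\cH$ has no base points. For a closed subspace $Q$, let $P_Q$ be the orthogonal projection onto it, and let $b_Q=\sum|s_i|^2$, summed over an orthonormal basis. The density $b_{\cH}$ is smooth, positive and $\Gamma$-invariant. In particular $\cH$ is infinite dimensional. For finite dimensional $Q$ put
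\[
u_Q=\tfrac12\log(b_{Q^\perp}/b_{\cH})=\tfrac12\log(1-b_Q/b_{\cH}).
\]
Taking $\omega$ to be a large multiple of $\Theta(A)$ makes every $u_Q$ admissible. The mean value inequality gives $\sum_g\sup_{gB}b_Q\leq C\dim Q$. Hence
\begin{equation}\label{few}
\{u_Q\leq-1\}\ \text{meets at most }C\dim Q\text{ of the translates }gB,
\end{equation}
and the numbers $\sup_{gB}|u_Q|$ are summable once finitely many are omitted.

The form $s\mapsto\int_B|s|^2$ defines a compact operator on $\cH$. Let $Q_\lambda$ be the span of its eigenvectors with eigenvalue at least $e^{-2\lambda}$, and put
\[
N(\lambda)=\dim Q_\lambda .
\]
For large $\lambda$ we have
\begin{equation}\label{basic}
1\leq N(\lambda)\leq C\lambda^n,\qquad u_{Q_\lambda}\leq-c\lambda\ \text{on }B.
\end{equation}
For the upper bound on $N$, cover $B$ by finitely many small coordinate balls and apply the Schwarz lemma to sections vanishing to order $C\lambda$ at their centers. The bound on $u_{Q_\lambda}$ holds on a small closed ball $B_0$ interior to $B$ by the mean value inequality, and then on $B$ by \eqref{harnack}.

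Let $W_k(y)$ be the orthogonal complement of the sections vanishing to order at least $k$ at $y$. Its dimension is at most $d_k=\binom{n+k-1}{n}$, and $u_{W_k(y)}$ has Lelong number at least $k$ at $y$. Largeness enters this section only through the following observation (compare \cite{Ta}).

\begin{lem}\label{jets}
If $x$ is free, then $\dim W_k(x)=d_k$ for all $k$.
\end{lem}

\begin{proof}
The function $u_{W_l(x)}$ is smooth outside an analytic set, which is compact by \eqref{few}. So its pole at $x$ is isolated. Use the weight $c\,u_{W_l(x)}$ in Theorem \ref{horm}, with $c$ small and fixed and $l$ large. This corrects a cut-off local section without changing its $(k-1)$-jet at $x$.
\end{proof}

The next two lemmas relate $N$ to volumes and to the group.

\begin{lem}\label{volume}
If $u$ is admissible and $u\leq-\lambda$ on $B$, with $\lambda\geq C$, then
\[
N(c\lambda)\leq C\vol\{u<-1\}.
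\]
\end{lem}

\begin{proof}
Replace $u$ by $\max(u,-\lambda)$. For a small fixed $c_0$, the weight $\varphi=c_0(u+e^u)$ satisfies
\[
\Theta(A)+dd^c\varphi\geq c_0(\omega+e^u\,i\partial u\wedge\dbar u).
\]
Let $\eta:\mathbb R\to[0,1]$ be smooth, zero on $(-\infty,-2]$ and one on $[-1,\infty)$. For a unit vector $s\in\cH$, Theorem \ref{horm} gives $v$ such that $s'=\eta(u)s-v$ is holomorphic and $\int|v|^2e^{-\varphi}\leq C\int_{u<-1}|s|^2$. Thus
\[
\|s-s'\|^2\leq C\int_{u<-1}|s|^2,\qquad\int_B|s'|^2\leq Ce^{-c_0\lambda}.
\]
If $s$ is an eigenvector in $Q_{c_0\lambda/4}$, the second bound gives $|\langle s',s\rangle|\leq Ce^{-c_0\lambda/4}\leq1/2$. The first bound then gives $\int_{u<-1}|s|^2\geq c$. Sum over an orthonormal basis of eigenvectors, and use the boundedness of $b_{\cH}$.
\end{proof}

With the notation of Proposition \ref{shadow}, put $F'=F\cup Fa^{-1}$.

\begin{lem}\label{pack}
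Let $Q,W\subset\cH$ be finite dimensional, and let $S\subset\Gamma$ be finite.
\begin{enumerate}
\item If $\operatorname{tr}(P_{gW}P_{Q^\perp})\leq\frac18\dim W$ for all $g\in SF'$, then $\dim Q\geq c|S|\dim W$.
\item If $u_Q\leq-\lambda$ on $gB$ for all $g\in S$, with $\lambda\geq C$, then $\dim Q\geq c|S|N(c\lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a measurable fundamental domain $\mathcal D$. For $T\subset\Gamma$, let $1_T$ be multiplication by the indicator of $T\mathcal D$ on all $L^2$ sections. One of $h=1,a$ satisfies $\|1_{h\Omega}P_W\|_2^2\geq\frac12\dim W$ in the Hilbert--Schmidt norm. For $s\in S'$ and $g=sh^{-1}$,
\[
\|1_{s\Omega}P_Q\|_2\geq\|1_{s\Omega}P_{gW}\|_2-\|P_{Q^\perp}P_{gW}\|_2\geq(\tfrac18\dim W)^{1/2}.
\]
The sets $s\Omega$ are disjoint, so squaring and summing proves (1).

For (2), \eqref{harnack} gives $u_Q\leq-c_1\lambda$ on $gB$ for $g\in SF'$. A unit vector of $Q^\perp$ therefore has norm at most $Ce^{-c_1\lambda}$ on $gB$. With $W=Q_{c_1\lambda/2}$, it follows that $\|P_{gW}P_{Q^\perp}\|\leq Ce^{-c_1\lambda/2}$. Now apply (1).
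\end{proof}

We can now show that $N$ has nearly maximal growth. The idea is that the jets at points of $B$ lie almost inside $Q_\lambda$, and that a Wronskian propagates this to about $N(\lambda/k)$ translates of $B$.

\begin{prop}\label{almost}
$N(\lambda)\geq c\lambda^{n-1/2}$ for large $\lambda$.
\end{prop}

\begin{proof}
Fix a large $k$, and put $d=d_k$ and $r=\lfloor d/16\rfloor$. The wedge product of the functionals $s\mapsto\partial^\alpha s(y)$, $|\alpha|<k$, is a holomorphic section
\[
w(y)\in\Lambda^d\cH^*\otimes(\det J^{k-1}L)_y .
\]
Here $\det J^{k-1}L=L^d\otimes K_X^{e}$ with $0\leq e\leq dk$, and we give it the metric induced by fixed metrics on $L$ and $K_X$. The function $|w|$ is $\Gamma$-invariant, and is not identically zero by Lemma \ref{jets}. Scale $w$ so that $\max|w|=1$, and let the maximum be attained at $x_k\in B$.

Let $Q=Q_\lambda$, and let $\Pi$ be the orthogonal projection of $\Lambda^d\cH^*$ onto
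\[
\bigoplus_{j\geq r}\Lambda^{d-j}Q^*\otimes\Lambda^j(Q^\perp)^*.
\]
For a constant $C_1\geq1$ independent of $k$ and $\lambda$, the function
\[
\phi=(C_1dk)^{-1}\log|\Pi w|
\]
is admissible or identically $-\infty$. On $B_0$ each of our functionals has norm at most $C_ke^{-\lambda}$ on $Q^\perp$, so $|\Pi w|\leq C'_ke^{-r\lambda}$ there. By \eqref{harnack}, once $\lambda\geq\lambda_0(k)$,
\begin{equation}\label{phi}
\phi\leq-c\lambda/k\quad\text{on }B,
\end{equation}
with $c$ independent of $k$.

Let $S=\{g:\phi\leq-T\text{ on }gB\}$. By \eqref{harnack} we can choose the constant $T\geq1$ so that $\phi\leq-1$ on $gB$ for all $g\in SF'$. For such $g$, the point $y=gx_k$ has $|w(y)|=1$ and $|\Pi w(y)|^2\leq1/4$.

Diagonalize the compression of $P_{Q^\perp}$ to $W_k(y)=gW_k(x_k)$, with eigenvalues $p_1,\dots,p_d$. Expanding the wedge product shows that $|\Pi w(y)|^2$ is the probability of at least $r$ successes in independent trials with success probabilities $p_i$. If $\sum p_i\geq2r$, Chebyshev's inequality would make this at least $1-2/r>1/4$. So $\sum p_i\leq d/8$. Lemma \ref{pack}(1), applied to the finite subsets of $S$, gives
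\[
|S|\leq Ck^{-n}N(\lambda).
\]

For $t\geq1$ apply Lemma \ref{volume} to $\max(\phi,u_Q)/t$, using \eqref{basic} and \eqref{phi}. The set where this function is less than $-1$ meets at most $CN(\lambda)$ translates $gB$, by \eqref{few}. If $g\notin S$, its volume in $gB$ is at most $Ce^{-ct}$, by \eqref{skoda} for $\phi/T$. Therefore, when $\lambda$ is large in terms of $k$ and $t$,
\[
N\Big(\frac{c\lambda}{kt}\Big)\leq C(k^{-n}+e^{-ct})N(\lambda).
\]
Taking $t=C\log k$ gives
\[
N(\lambda)\geq ck^nN\Big(\frac{\lambda}{Ck\log k}\Big)\qquad(\lambda\geq\lambda_1(k)).
\]
Fix $k$ with $ck^n\geq(Ck\log k)^{n-1/2}$ and iterate.
\end{proof}

We shall pass to psh limits twice, by means of the following lemma.

\begin{lem}\label{limit}
Let $\lambda_j\to\infty$, and let $R_j\subset\cH$ be subspaces. Suppose that for each $\theta\in(0,1]$ we have $\dim R_j\leq C\theta^{-q}N(\theta\lambda_j)$ for all large $j$. Then a subsequence of $u_{R_j}/\lambda_j$ converges in $L^1_{\rm loc}$ to a psh function $U\leq0$ with
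\[
\#\{g:\sup_{gB}U<-\theta\}\leq C\theta^{-q}\qquad(0<\theta\leq1).
\]
\end{lem}

\begin{proof}
By Lemma \ref{pack}(2), for large $j$ there are at most $C\theta^{-q}$ translates of $B$ on which $u_{R_j}\leq-\theta\lambda_j$. Taking $\theta=1$ shows that no subsequence tends to $-\infty$ locally uniformly. So a subsequence converges. The limit is psh because $\omega/\lambda_j\to0$, and Hartogs' lemma transfers the count to it.
\end{proof}

It remains to remove the loss in the exponent. We do this by comparing $N(\lambda)$ with a polynomial in $\lambda$.

\begin{prop}\label{sharp}
$N(\lambda)\geq c\lambda^n$ for large $\lambda$.
\end{prop}

\begin{proof}
{\em A barrier.} Since $N(\lambda)/\lambda^{n+1}$ is eventually positive and tends to zero, it has record minima at a sequence of integers $\lambda_j\to\infty$. Lemma \ref{limit} then applies to $R_j=Q_{\lambda_j}$ with $q=n+1$. By \eqref{basic}, we may scale the limit so that $U\leq-1$ on the interior of $B$. Put $\theta_g=-\sup_{gB}U$. Every positive multiple of $U$ is admissible, so \eqref{skoda} gives
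\[
\sum_g\vol(gB\cap\{U\leq-\tfrac12\})\leq C\sum_ge^{-c/\theta_g}<\infty .
\]

Choose a large, smoothly bounded, relatively compact domain $R\supset B$. Cover $\partial R$ by the interiors of finitely many translates $g_iB$ that meet it, and put $U_i=U\circ g_i^{-1}$. If $R$ is large enough, the $g_i^{-1}$ lie far out in the tail of the series above. So there is a compact set $K\subset B$ of positive measure on which all $U_i>-\frac12$. The bounded psh functions
\[
\Phi_1=\sum_i\max(U_i,-1),\qquad\Phi_2=\sum_i\max(U_i,-\tfrac12)
\]
agree on $K$, and $\Phi_1\leq\Phi_2-\frac12$ near $\partial R$.

{\em An upper bound.} Let $u$ be the upper semicontinuous regularization of the supremum of all admissible functions that are at most $-\lambda$ on $K$. Then $-\lambda\leq u\leq0$, and $u=-\lambda$ almost everywhere on $K$. By the usual balayage argument $\omega_u^n=0$ on $\{u<0\}\setminus K$. The inequality for $\max(u,0)$ gives $\omega_u^n\leq\omega^n$ on $\{u=0\}$. Hence
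\begin{equation}\label{mass}
\omega_u^n-\omega^n\leq1_K\,\omega_u^n-1_{\{u<0\}}\,\omega^n.
\end{equation}
Since $u\geq u_{Q_{C\lambda}}$, the numbers $\sup_{gB}|u|$ are summable. For cutoffs $\chi_l$ exhausting $Y$ with uniformly bounded $C^2$ norms, the Chern--Levine--Nirenberg bounds therefore give
\[
\int\chi_l(\omega_u^n-\omega^n)=\sum_{j<n}\int u\,dd^c\chi_l\wedge\omega_u^j\wedge\omega^{n-1-j}\longrightarrow0.
\]
With \eqref{mass} this shows that $\vol\{u<0\}\leq C\int_K\omega_u^n$.

Now consider $\max(u+6\lambda\Phi_1,\ 6\lambda\Phi_2-2\lambda)$. The first entry is strictly larger on $K$, and the second is strictly larger near $\partial R$. Locality and Stokes' formula, together with \eqref{harnack} and Lemma \ref{volume}, yield
\[
N(c\lambda)\leq C\int_K\omega_u^n\leq C\int_R(\omega+6\lambda\,dd^c\Phi_2)^n .
\]
By Proposition \ref{almost} the polynomial on the right has degree $n$. Scaling $\Phi_2$, we obtain a psh function $\Phi:Y\to[-1,0]$ with $\int_R(dd^c\Phi)^n>0$.

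{\em A lower bound.} Let $Q=Q_\lambda$. By \eqref{harnack} and \eqref{basic}, there is $c_2>0$ such that $u_Q<-c_2\lambda-1$ on $R$ for large $\lambda$. The functions
\[
v=\max(u_Q,\ c_2\lambda\Phi-1),\qquad v'=\max(u_Q,-1)
\]
agree outside the compact set $Z=\{u_Q\leq-1\}$, which contains $R$. So
\[
(c_2\lambda)^n\int_R(dd^c\Phi)^n\leq\int_Z\omega_v^n=\int_Z\omega_{v'}^n\leq CN(\lambda).
\]
The last step uses \eqref{few} and the Chern--Levine--Nirenberg bound for $-1\leq v'\leq0$ on each translate of $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{green}]
By Proposition \ref{sharp}, Lemma \ref{limit} applies to $R_j=W_j(x)$ with $\lambda_j=j$ and $q=n$. Each $u_{R_j}/j$ has Lelong number at least $1$ at $x$. So does the limit, by upper semicontinuity of Lelong numbers.
\end{proof}

\section{From Green functions to Todd genera}

It is well known that a Green function which is bounded away from its pole produces $L^2$ canonical forms; see for instance \cite{CZ}. Ours may be very negative on thin sets accumulating anywhere, so a different argument is needed. We give it in a relative form that will also serve for Theorem \ref{novikov}. Until the proof of Theorem \ref{main}, the group $\Gamma$ is arbitrary.

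Let $h:M\to S$ be a surjective morphism of connected smooth projective varieties, with $d=\dim S\geq1$, which is smooth over a Zariski open set $S^\circ$. Let $\widetilde M\to M$ be a $\Gamma$-cover, possibly disconnected, which over $S^\circ$ is pulled back from a $\Gamma$-cover $\widetilde S^\circ$.

A {\em Green weight} at a finite set $\Sigma\subset\widetilde S^\circ$ is a psh function $\psi\leq0$ on $\widetilde S^\circ$ such that:
\begin{enumerate}
\item[(i)] its Lelong numbers are positive on $\Sigma$;
\item[(ii)] for each $\delta>0$ they are less than $\delta$ on some punctured neighborhood of $\Sigma$;
\item[(iii)] $\psi\circ g\to0$ locally in measure as $g\to\infty$ in $\Gamma$.
\end{enumerate}

Let $E_j=h_*\Omega^j_{M/S}$ on $S^\circ$. This is the top Hodge bundle of a polarized variation of Hodge structure, so its Hodge metric is Nakano semipositive \cite{Gri}. Sections of $K_S\otimes E_j$ are the $(d+j)$-forms upstairs that are locally divisible by $ds_1\wedge\dots\wedge ds_d$. The two $L^2$ norms agree up to a constant. In particular an $L^2$ holomorphic section over $\widetilde S^\circ$ extends to an $L^2$ holomorphic form on all of $\widetilde M$.

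\begin{prop}\label{extend}
If there is a Green weight at $\Sigma$, the $L^2$ holomorphic sections of $K_S\otimes E_j$ over $\widetilde S^\circ$ realize all finite jets at $\Sigma$.
\end{prop}

\begin{proof}
We first allow poles along an ample divisor and then remove them. Choose a very ample divisor $D=\{\sigma=0\}$ on $S$ which misses the image of $\Sigma$ and has smooth pullback to $M$. Give $\cO(D)$ a metric of positive curvature $\omega_D$, with $|\sigma|\leq1$. Shrink $S^\circ$ around the image of $\Sigma$ so that it is affine and misses $D$. Then $\widetilde S^\circ$ has a complete K\"ahler metric.

For $0\leq\epsilon\leq1$ let $\cE_\epsilon$ be the space of holomorphic sections with
\[
\|\beta\|_\epsilon^2=\int|\beta|^2|\sigma|^{2\epsilon}<\infty .
\]
For such $\beta$ we have $\|\sigma\beta\|\leq\|\beta\|_\epsilon$, so $\sigma\beta$ is holomorphic on all of $\widetilde M$.

Fix an order of jets. Multiply $\psi$ by a constant so that holomorphic germs which are square integrable against $e^{-\psi}$ have zero jets at $\Sigma$. Suppose, for a contradiction, that a nonzero functional $\ell$ on the jets vanishes on $\cE_0$. Put
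\[
m(\epsilon)=\min\{\|\beta\|_\epsilon^2:\beta\in\cE_\epsilon,\ \ell(\beta)=1\}\qquad(\epsilon>0).
\]

{\em Cutting along $\psi$.} Let $\eta:\mathbb R\to[0,1]$ be smooth, one on $(-\infty,-2]$ and zero on $[-1,\infty)$. For $t\geq0$ put $\eta_t=\eta(\psi+t)$ and
\[
\varphi=\psi+\log(e^\psi+e^{-t})-\epsilon\log|\sigma|^2 .
\]
Then
\[
dd^c\varphi\geq\epsilon\omega_D+c\,i\partial\eta_t\wedge\dbar\eta_t,\qquad
\tfrac12e^{-\psi}\leq e^{-\varphi}|\sigma|^{-2\epsilon}\leq e^{-2\psi}.
\]
Let $0\leq\chi\leq1$ be smooth and equal to one near $\Sigma$, and let $\beta_0$ be holomorphic near its support. Correcting $\chi\eta_t\beta_0$ by Theorem \ref{horm} gives a holomorphic $\beta$ with
\begin{equation}\label{cut}
\|\beta\|_\epsilon^2\leq C\int_{\psi\leq-t-1}\big(e^{2t}\chi^2+\epsilon^{-1}|\dbar\chi|^2e^{-2\psi}\big)|\beta_0|^2|\sigma|^{2\epsilon},
\end{equation}
whenever the right side is finite. Near $\Sigma$, both the correction and $(1-\eta_t)\beta_0$ are square integrable against $e^{-\psi}$. So $\beta$ and $\beta_0$ have the same jets.

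We use \eqref{cut} twice. Given $p>0$, condition (ii) and Skoda's theorem let us choose $\chi$ with small support so that $e^{-(p+2)\psi}$ is integrable on the support of $d\chi$. Take a local $\beta_0$ with $\ell(\beta_0)=1$, and choose $t$ with $e^{-pt}=\epsilon$. We get
\begin{equation}\label{slow}
m(\epsilon)\leq C_p\,\epsilon^{-2/p}\qquad\text{for every }p>0.
\end{equation}
Next let $\beta_\epsilon$ be the minimizer, rescaled so that $\|\beta_\epsilon\|_\epsilon=1$. Let $\mu_\epsilon$ be the probability measure $|\beta_\epsilon|^2|\sigma|^{2\epsilon}$ on $\widetilde M$, and let $Z\subset\widetilde M$ be the preimage of $\{\psi\leq-1\}$. Take $\chi=1$, $t=0$ and $\beta_0=\beta_\epsilon$ in \eqref{cut}. Minimality gives
\begin{equation}\label{stay}
\mu_\epsilon(Z)\geq c,
\end{equation}
with $c$ independent of $\epsilon$.

{\em No mass collects along $D$.} By \eqref{slow} there is a sequence $\epsilon\to0$ along which $m(2\epsilon)/m(\epsilon)\to1$. Indeed, otherwise $m$ would grow like a power of $1/\epsilon$. Since $\int|\sigma|^{2\epsilon}d\mu_\epsilon\geq m(2\epsilon)/m(\epsilon)$, along this sequence
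\[
\delta_\epsilon:=\int(1-|\sigma|^{2\epsilon})\,d\mu_\epsilon\longrightarrow0.
\]

Cover $M$ by finitely many small coordinate polydiscs whose concentric halves still cover, and lift them to $\widetilde M$. We may assume that each polydisc $P$ either stays away from $h^{-1}D$, or has coordinates $(z,w)$ with $|\sigma|\leq|z|\leq C|\sigma|$ and $|z|\leq1$. In the second case write $\beta_\epsilon=f(z,w)/z$, with $f$ holomorphic and vector valued. The mean value inequality on circles gives
\[
\int_P(1-|\sigma|^{2\epsilon})\,d\mu_\epsilon\geq\frac c\epsilon\int|f(0,w)|^2dw .
\]
On the half polydisc, Cauchy's estimates give
\[
|\beta_\epsilon|^2\leq C|f(0,w)|^2/|z|^2+C\int_P|\sigma\beta_\epsilon|^2 .
\]
In the first case the same bound holds without its first term. Multiply by $|\sigma|^{2\epsilon}$, integrate over $Z$ and sum over $P$ to obtain
\begin{equation}\label{unif}
\mu_\epsilon(Z)\leq C\delta_\epsilon+C\sum_P\vol(Z\cap P)\int_P|\sigma\beta_\epsilon|^2 .
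\end{equation}

{\em The contradiction.} Since $\|\sigma\beta_\epsilon\|\leq1$, we may assume that $\sigma\beta_\epsilon$ converges locally uniformly on $\widetilde M$, say to $\sigma\beta_*$. By Fatou's lemma $\beta_*\in\cE_0$, so $\ell(\beta_*)=0$. Minimality then gives $\langle\beta_\epsilon,\beta_*\rangle_\epsilon=0$. But $|\sigma|^\epsilon\beta_\epsilon\to\beta_*$ weakly and $|\sigma|^\epsilon\beta_*\to\beta_*$ strongly in $L^2$. So $\beta_*=0$.

Thus each integral in the sum in \eqref{unif} tends to zero, and their total is bounded. By (iii), $\vol(Z\cap P)\to0$ as $P$ goes to infinity. Hence $\mu_\epsilon(Z)\to0$, contradicting \eqref{stay}.
\end{proof}

\begin{lem}\label{vanish}
Take $M=S$ and $h$ the identity. If Green weights exist at a dense set of points, then $\widetilde M$ has no nonzero $L^2$ holomorphic $p$-form for $p<d$.
\end{lem}

\begin{proof}
Such a form $\beta$ is closed, since $\widetilde M$ is complete and K\"ahler. So
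\[
T=i^{p^2}\beta\wedge\bar\beta\wedge\omega^{d-p-1}
\]
is smooth, closed, positive and integrable. Let $\psi$ be a Green weight at a point $x$ with $\beta(x)\neq0$. Being negative, it extends to a psh function on $\widetilde M$. Put $V=e^\psi$. With cutoffs as before,
\[
2\int\chi_l\,i\partial V\wedge\dbar V\wedge T\leq\int\chi_l\,dd^c(V^2)\wedge T=\int V^2dd^c\chi_l\wedge T\longrightarrow0.
\]
Since $T(x)\neq0$, the Sobolev function $V$ is annihilated by a smooth nonvanishing real vector field near $x$. So $\psi$ is invariant, almost everywhere, under the local flow. For large $q$, the set of points near which $e^{-q\psi}$ is not integrable contains $x$, by (i), and hence contains an arc through $x$. This contradicts (ii) and Skoda's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\psi$ be as in Theorem \ref{green}. By compactness, $\psi\circ g\to0$ in $L^1_{\rm loc}$. So for every $\delta>0$ the set where its Lelong number is at least $\delta$ is compact. It is analytic by Siu's theorem \cite{Si}, so it misses a punctured neighborhood of any free point. A finite sum of such functions is therefore a Green weight at any given finite set of free points.

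Proposition \ref{extend}, with $M=S=X$ and $j=0$, gives the statement about jets. Let $h^p$ be the $\Gamma$-dimension of the space of $L^2$ holomorphic $p$-forms. Then $h^n>0$, and $h^p=0$ for $p<n$ by Lemma \ref{vanish}. The conjugates of these forms are the $L^2$ harmonic $(0,p)$-forms, so Atiyah's index theorem \cite{At} gives
\[
\chi(X,\cO_X)=\sum_p(-1)^ph^p=(-1)^nh^n.\qedhere
\]
\end{proof}

\section{Applications to Maps and Group Actions}

When the cover is generically large, the question of \cite{BW} about homology equivalences has a very rigid answer.

\begin{cor}\label{rigid}
Let $X$ be as in Theorem \ref{main}, and let $f:X'\to X$ be a morphism from a connected smooth projective variety. If $f$ is generically finite of degree greater than one, then $\chi(X',K_{X'})>\chi(X,K_X)$. If $f$ is a rational homology equivalence, in particular if it is one on $\Gamma$-covers, then it is an isomorphism.
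\end{cor}

\begin{proof}
Acylindrical hyperbolicity passes to finite index subgroups and to quotients by finite normal subgroups \cite{MO}. So in the first case Theorem \ref{main} and its proof apply to each component of the induced cover of $X'$. Thus $\chi(X',K_{X'})$ is the $\Gamma$-dimension of its space of $L^2$ canonical forms. The forms pulled back from $Y$ make up a closed subspace of dimension $\chi(X,K_X)$. It is a proper subspace, because its members cannot be prescribed independently at two points of a general fiber.

A rational homology equivalence has nonzero degree and preserves Hodge numbers, so it is birational by the first part. It also preserves $b_2$, so it has no exceptional divisor. Since $X$ is smooth, it is an isomorphism.
\end{proof}

For Theorem \ref{novikov} we need the Shafarevich map of Campana and Koll\'ar \cite{Ca,Ko2}. This is a dominant rational map $h:M\dashrightarrow S$ with connected general fibers. An irreducible subvariety through a very general point is contracted by $h$ exactly when the fundamental group of its normalization has finite image in $\pi$. Since $\pi$ is infinite, $d=\dim S\geq1$.

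The hypotheses of Theorem \ref{novikov} are unchanged by passing to higher smooth birational models, equivariant ones in case (2). So are the conclusions, by the argument of \cite{BW}: the derived pushforward of the structure sheaf under a modification is the structure sheaf, and one applies the Riemann--Roch theorems of \cite{BFM,BFQ}. We may therefore assume that $S$ is smooth and projective, and that $h$ is a morphism, smooth outside a normal crossing divisor of $S$. In case (2) we take $h$ equivariant.

The image in $\pi$ of the fundamental group of a general fiber is a finite normal subgroup. Let $\Gamma$ be the quotient of $\pi$ by it. Over a small Zariski open set $S^\circ$, the $\Gamma$-cover of $M$ is pulled back from a cover $\widetilde S^\circ$.

\begin{lem}\label{base}
For $S^\circ$ small enough, there is a Green weight at every finite set $\Sigma$ of very general points of $\widetilde S^\circ$.
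\end{lem}

\begin{proof}
Let $X\subset M$ be a very general complete intersection of dimension $d$. Its $\Gamma$-cover $Y$ is connected, by the Lefschetz theorem. Shrink $S^\circ$ so that $X\to S$ is finite and \'etale over it. The defining property of $h$ shows that $Y$ is generically large. The points of $Y$ above $\Sigma$ are free, so $Y$ has a Green weight at them. Sum it over the fibers of the finite \'etale map to $\widetilde S^\circ$. Conditions (i)--(iii) are preserved.
\end{proof}

Let $\underline E\pi$ be the classifying space for proper actions. The map $B\pi\to\underline E\pi/\pi$ is a rational homology equivalence, and a homotopy equivalence if $\pi$ is torsion free.

\begin{lem}\label{factor}
The composite $M\to B\pi\to\underline E\pi/\pi$ factors through $h$ up to homotopy.
\end{lem}

\begin{proof}
Let $\Delta\subset S$ be a polydisc such that $h$ is smooth off its coordinate hyperplanes. Modulo the image of a general fiber, $\pi_1(h^{-1}\Delta)$ is abelian and is generated by the meridians of these hyperplanes. Each meridian has finite order there: take a small holomorphic disc in $M$ centered over a general point of the hyperplane and not contained in its preimage. So $\pi_1(h^{-1}\Delta)$ has finite image in $\pi$.

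Cover $S$ by finitely many such polydiscs. The components of their preimages cover the $\pi$-cover of $M$, and $\pi$ acts on the nerve with finite stabilizers. A partition of unity on $S$ gives an equivariant map to the nerve which is constant on connected components of fibers. Compose with an equivariant map from the nerve to $\underline E\pi$, and divide by $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{novikov}]
We use Koll\'ar's theorem \cite{Ko1} that the sheaves $R^qh'_*K_{M'}$ are torsion free, for any surjective morphism $h':M'\to S$ from a smooth projective variety. By Grothendieck duality it has the following consequence:
\begin{equation}\label{tf}
\text{a direct summand of }Rh'_*\cO_{M'}\text{ that vanishes generically is zero.}
\end{equation}
Note also that our hypotheses descend from $\pi$-covers to $\Gamma$-covers, by taking invariants under the finite kernel.

(1) Put $h'=hf$, and let $F$ and $F'$ be the fibers of $h$ and $h'$ over a very general point. Let $\beta$ be a holomorphic $j$-form on $F'$. By Lemma \ref{base} and Proposition \ref{extend} for $h'$, there is an $L^2$ holomorphic form on the $\Gamma$-cover of $M'$ which is divisible by $ds_1\wedge\dots\wedge ds_d$ and has value $\beta$ on a lift of $F'$. By hypothesis it is pulled back from the cover of $M$. The form downstairs is also divisible by $ds_1\wedge\dots\wedge ds_d$, because $f$ is dominant. So $\beta$ comes from $F$.

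By Hodge symmetry, $H^*(F,\cO)\to H^*(F',\cO)$ is an isomorphism. The map $\cO_M\to Rf_*\cO_{M'}$ splits, by the trace from a smooth multisection. So the cone of $Rh_*\cO_M\to Rh'_*\cO_{M'}$ is a direct summand of the target, and it is zero by \eqref{tf}. By \cite{BFM}, the Dolbeault classes of $M$ and $M'$ have the same image in the topological $K$-homology of $S$. Lemma \ref{factor} gives both assertions.

(2) Suppose that $\tau\in G$ moved a very general point $s$ of $\widetilde S^\circ$. Proposition \ref{extend} with $j=0$ would give an $L^2$ form vanishing at $s$ but not at $\tau s$, contrary to invariance. So $G$ acts trivially on the base. The same proposition now shows that $G$ acts trivially on the holomorphic forms of a very general fiber, and hence on $H^*(F,\cO)$. By \eqref{tf}, the nontrivial isotypic summands of $Rh_*\cO_M$ vanish.

The Lefschetz--Riemann--Roch theorem \cite{BFQ} identifies
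\[
(hi)_*\Big(\frac{\Td(M^\tau)}{\operatorname{ch}_\tau(\lambda_{-1}\nu^*)}\cap[M^\tau]\Big)
\]
with the sum of the Riemann--Roch classes of the $\tau$-eigensummands of $Rh_*\cO_M$, each multiplied by its eigenvalue. Only the eigenvalue $1$ occurs, so this is $h_*(\Td(M)\cap[M])$. Apply Lemma \ref{factor}.
\end{proof}

Green weights from different quotients can also be combined. This takes care of subdirect products, which are usually not acylindrically hyperbolic.

\begin{cor}
Let $\pi_1(X)$ have acylindrically hyperbolic quotients $\Gamma_1,\dots,\Gamma_r$. If the cover associated to $\pi_1(X)\to\prod\Gamma_i$ is generically large, then $\chi(X,K_X)>0$.
\end{cor}

\begin{proof}
We may divide each $\Gamma_i$ by a finite normal subgroup, as above. Let $x$ be a very general point of the cover. Pull back Green weights at the images of $x$ from Lemma \ref{base}, over a Zariski open set where the $r$ Shafarevich maps are submersions, and take their maximum. Its Lelong number is the minimum of theirs. The $r$ fibers through $x$ meet in a set in which $x$ is isolated, so (i) and (ii) hold. Condition (iii) holds because an element outside a large finite subset of $\prod\Gamma_i$ has a large coordinate. Conclude by Proposition \ref{extend}, Lemma \ref{vanish} and Atiyah's theorem.
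\end{proof}

Several questions are left open.
\begin{enumerate}
\item Does Theorem \ref{main} hold whenever $\Gamma$ has no infinite amenable normal subgroup? Some hypothesis is needed, even for varieties of general type, by \cite{EL}.
\item Does Theorem \ref{novikov} have an analogue for the higher $T_y$-genera, under homological hypotheses? The torsion freeness behind \eqref{tf} is special to the edge of the Hodge diamond.
\item Do these results hold for compact K\"ahler manifolds? Our counting function depends on an ample line bundle.
\end{enumerate}

\end{document}
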